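\documentclass[12pt]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\gap}{\operatorname{gap}}
\newcommand{\TV}{\mathrm{TV}}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\eps}{\varepsilon}
\allowdisplaybreaks

\title{Spectral gap and worst-case mixing\\ for hard spheres with local moves}
\author{Claude}
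\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the Metropolis algorithm for $N$ hard spheres in a convex container or a torus of size $L$, in which one sphere at a time attempts a displacement of size at most $h$. For every dimension $d\ge2$ and every $h>0$ we prove that, below a positive density, the spectral gap on the whole configuration space is of exact order $L^{-2}$. The chain mixes in $O(NL^2\log L)$ sweeps from every initial configuration, jammed ones included. In particular, it is irreducible in the thermodynamic limit. The proof compares nonlocal quadratic forms along chains of balls, and it dissolves dense regions from a centre chosen by the maximal function.
\end{abstract}

\noindent{\it AMS Subject Classification}: 60J27, 60K35, 82C22, 52C17, 26D15\\
\noindent{\it Keywords}: Hard spheres, Metropolis algorithm, nonlocal Dirichlet forms, Poincar\'e inequalities, mixing times

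\section{Introduction}
\subsection{Motivation and Setup}

The Metropolis algorithm was invented in order to sample configurations of hard discs \cite{Met53}. One disc at a time attempts a small random displacement, and the attempt is cancelled if it creates an overlap. We ask how fast this chain reaches equilibrium when the number of discs is proportional to the volume.

An example shows the difficulty. Confine the centres of discs of diameter one to a closed planar ball of radius $L$. Suppose that $N\approx2\pi L$ centres sit on the boundary circle and that each disc touches its two neighbours. The density is of order $1/L$, and yet no disc can slide in any direction. A disc can, however, jump inwards by a distance $1/L$. So even at very low density, the motion of the chain depends on the step size and on the size of the empty regions.

\medskip

The convergence problem is discussed in Diaconis's survey \cite[Section 4]{Dia09}. Diaconis, Lebeau and Michel \cite{DLM11} prove irreducibility and exponential convergence from every starting point, for discs in a box and small steps. They assume $N\le\alpha L$ with a small constant $\alpha$, so the density tends to zero, and their constants depend on $N$. Building on work of B\"or\"oczky \cite{Bor64}, Kahle \cite{Kah09} constructs stable configurations of $N=O(L)$ discs in a square. Hence that assumption cannot be relaxed uniformly in the step size. H\"ollmer et al.\ \cite{Hol21} study the escape from such configurations and note that the step size needed to leave them tends to zero as $N$ grows. Baryshnikov, Bubenik and Kahle \cite[Section 6]{BBK14}, motivated by the ergodicity of these chains, ask whether connectivity of the configuration space can extend to the thermodynamic limit.

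At positive density, rapid mixing is known in dimension one \cite{KMM03,RW05}. It is also known for chains that relocate a sphere anywhere in the container \cite{KMM03,HM14} and for chains that create and delete spheres \cite{HPP22,KVZ26,Goe26}. These last two kinds of chain can remove a sphere from the middle of a dense block. We know of no earlier bound on the spectral gap or on the worst-case mixing time for local moves at positive density in dimension $d\ge2$. We prove such bounds for all sufficiently small densities.

\medskip

Our starting point is an idea of Kassmann and Wagner \cite{KW18}. They compare a nonlocal form that allows all jumps in a domain with one that allows only jumps between mutually visible points. Under their Condition~B, a forbidden jump is replaced by a chain of allowed jumps whose intermediate points are averaged over cubes. They then derive Poincar\'e inequalities by telescoping averages over an increasing family of sets. We carry out both steps in the configuration space. There, the obstacles are the other spheres, and they have to be moved before a chain exists.

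\medskip

We now fix the setting. The spheres have diameter one and their centres lie in $\Lambda$.

\medskip\noindent
{\bf Condition A:} Either $\Lambda\subset\R^d$ is compact and convex with $B(0,L)\subset\Lambda\subset\overline{B}(0,\kappa L)$, or $\Lambda$ is the torus $\R^d/(2L\Z)^d$ and $\kappa=\sqrt d$.

\medskip\noindent
Let $\mu$ be the normalized Lebesgue measure on
\[
\Omega=\{x\in\Lambda^N : |x_i-x_j|\ge1\text{ for all }i\ne j\}.
\]
Write $x^{i,w}$ for $x$ with $x_i$ replaced by $w$. We call $x\to x^{i,w}$ a \emph{move} and $(x_j)_{j\ne i}$ its \emph{environment}. In the Metropolis chain each sphere $i$ carries an independent Poisson clock of rate one. When it rings, a point $w$ is drawn uniformly from $x_i+[-h,h]^d$, and the move is made if $x^{i,w}\in\Omega$. One unit of time is called a sweep. The transition function $P_t$ is reversible with respect to $\mu$. For $f\in L^2(\mu)$ and $A\subset\Lambda$ set
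\begin{gather*}
\nabla_{i,w}f(x)=\one_\Omega(x^{i,w})\big(f(x^{i,w})-f(x)\big),\qquad
\Gamma_i(x)=\int_{x_i+[-h,h]^d}|\nabla_{i,w}f(x)|^2\dd w,\\
\cE(f;A)=\frac1{2(2h)^d}\sum_{i=1}^N\int_\Omega\one_A(x_i)\Gamma_i(x)\,\mu(\mathrm dx).
\end{gather*}
The Dirichlet form of the chain is $\cE(f)=\cE(f;\Lambda)$. Its spectral gap, denoted by $\gap$, is the infimum of $\cE(f)/\Var_\mu f$ over nonconstant $f$.

\subsection{Results}

The main result is a Poincar\'e inequality with diffusive scaling.

\begin{theorem}\label{thm:gap}
Let $d\ge2$, $h>0$ and $\kappa\ge1$. There are $\rho_0>0$ and $C\ge1$, depending only on $d,h,\kappa$, with the following property. If $\Lambda$ satisfies Condition~A and $1\le N\le\rho_0L^d$, then
\[
\Var_\mu f\le CL^2\,\cE(f)\qquad(f\in L^2(\mu)).
\]
Moreover, $C^{-1}L^{-2}\le\gap\le CL^{-2}$.
\end{theorem}

The second result concerns arbitrary starting points. It covers the lattice configurations from which simulations are usually started, as well as dense blocks and the stable configurations mentioned above.

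\begin{theorem}\label{thm:mix}
Under the same assumptions, and with $\rho_0$ and $C$ suitably chosen,
\[
\sup_{x\in\Omega}\|P_t(x,\cdot)-\mu\|_{\TV}\le\delta
\qquad\big(0<\delta<\tfrac12,\ t\ge CNL^2\log(L/\delta)\big).
\]
In particular, any two configurations in $\Omega$ are joined by finitely many allowed Metropolis steps.
\end{theorem}

The density $\rho_0$ is small, and we make no claim about the whole fluid phase. It has to depend on $h$, see Remark~\ref{rem:sharp}. The order of the gap is optimal, whereas the bound on the mixing time exceeds our lower bound by a factor $N\log L$. The spheres are updated in random order, not cyclically as in \cite{Met53}. The question in \cite{BBK14} about continuous paths in $\Omega$ is not decided here. Theorem~\ref{thm:mix} gives the connectivity that the algorithm needs.

\medskip

Neither theorem can be obtained by discarding a set of configurations of small measure. A function $f$, or the initial law, may be concentrated on configurations in which all spheres form one dense block. Nor can one induct over all sub-boxes, since the chain in a dense sub-box may be reducible. Instead we use the maximal inequality to find, for \emph{every} configuration, many centres around which all balls have low density. We decompose the variance along the balls around such a centre. In each term the spheres inside the ball are in equilibrium, however atypical the outside may be. This leaves enough room to carry spheres through the ball.

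Several ingredients have well-known ancestors. Comparison along paths goes back to \cite{DS93}, among others. Martingale decompositions for conservative dynamics are due to Lu and Yau \cite{LY93}. Absorbing the failure of a likely constraint into the variance is an idea from kinetically constrained models \cite{MT19}. The exchange of a cluster between two copies is van den Berg's \cite{vdB93}. Moving discs one at a time in a monotone order is standard in reconfiguration problems \cite{BDP08}.

\subsection{Organization of the article and notation}

\emph{Organization:} Section~\ref{sec:comp} bounds the energy of a class of long moves by $\cE$. Section~\ref{sec:poin} shows that these moves control the variance, proves both theorems, and discusses sharpness.

\medskip\noindent
\emph{Notation:} The letters $c,C$ denote positive constants that depend only on $d,h,\kappa$ and may change from line to line. They never depend on $\rho_0$, $N$ or $L$. Since $N\ge1$, making $\rho_0$ small also makes $L$ large. Balls $B(a,r)$ are open, and $\omega_d=|B(0,1)|$. On the torus, distances and balls refer to the torus metric unless stated otherwise.

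\section{Comparison of quadratic forms}\label{sec:comp}

The goal of this section is Proposition~\ref{prop:comp}. We first treat moves inside a ball that contains few spheres, at a cost exponential in its volume. We then chain such balls along a segment. On the torus, all balls in Lemmas~\ref{lem:park} and~\ref{lem:open} have radius below $L/2$, and we identify them with Euclidean balls.

Displaying the step size in the notation, we have
\begin{equation}\label{eq:mono}
\cE_{h'}(f)\ge(h/h')^d\,\cE_h(f)\qquad(h'\ge h).
\end{equation}
So we may assume $h\le1$ in the proof of the Poincar\'e inequality.

We use the weak type maximal inequality in the following form, which is immediate from the Vitali covering lemma. Given $n$ points in $\R^d$ and $\lambda>0$,
\begin{equation}\label{eq:max}
\big|\{a : \text{some }\overline B(a,s)\text{ contains more than }\lambda s^d\text{ of the points}\}\big|\le5^d\omega_d\,n/\lambda.
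\end{equation}

Enumerate $10\Z^d$ as $\xi_0=0,\xi_1,\xi_2,\dots$ by nondecreasing norm, so that $|\xi_m|\le C_dm^{1/d}$. Set $\sigma=1/(16\kappa)$ and fix $\eps>0$ with
\begin{equation}\label{eq:eps}
\eps^{-1/d}\ge\max\{4/h,\ 40/\sigma,\ 4C_d/\sigma\}.
\end{equation}

\begin{definition}
A configuration is \emph{light} in $B(a,R)$ if, for every $0<s\le R$, the ball $\overline B(a,s)$ contains at most $\eps s^d$ centres.
\end{definition}

\begin{lemma}\label{lem:park}
Let $B=B(a,R)$ with $R\ge1$ and $B(a,\sigma R)\subset\Lambda$. On the torus assume $R\le L/4$. Then
\[
\sum_i\int_\Omega\int_B\one\{x_i\in B;\ x\text{ and }x^{i,w}\text{ are light in }B\}\,|\nabla_{i,w}f(x)|^2\dd w\,\mu(\mathrm dx)\le e^{CR^d}\cE(f;B).
\]
\end{lemma}

\begin{proof}
Put $\delta_0=\sigma h^2/20$. We call the points $a+\xi_m$ sites. Let $Y_m$ be independent and uniform in $B(a+\xi_m,\delta_0)$. For a light $x$ with $x_i\in B$, define the \emph{parked} configuration $\pi_ix$ as follows. Sphere $i$ is put at $Y_0$. The other spheres in $B$, listed by increasing distance from $a$, are put at $Y_1,Y_2,\dots$. Ties form a null set.

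The configuration $\pi_ix$ does not depend on $x_i$. By the symmetry between $x_i$ and $w$, the left side of the claim is at most
\begin{equation}\label{eq:parked}
4|B|\sum_i\int_\Omega\one\{x_i\in B,\ x\text{ light}\}\,\E\big(f(x)-f(\pi_ix)\big)^2\mu(\mathrm dx).
\end{equation}
We pass from $x$ to $\pi_ix$ in at most $\eps R^d$ stages. Each stage parks one sphere, in the order of increasing distance from $a$.

\emph{One stage.} Let $y$ be the configuration before stage $p$, and let $j$ be the sphere to be parked. Take $a$ as the origin, and put $u=y_j$ and $s=|u|$. Lightness gives $p\le\eps s^d$. By \eqref{eq:eps}, we have $s\ge\max\{4/h,40/\sigma\}$, and the occupied sites and the target site lie in $\overline B(0,\sigma s/4)$.

Every other unparked centre $v$ satisfies $|v|\ge s$ and $|u-v|\ge1$. For $h/2\le t\le s$ put $\tau=1-t/s$. Then
\begin{equation}\label{eq:key}
|\tau u-v|^2=\tau|u-v|^2+(1-\tau)|v|^2-\tau(1-\tau)s^2\ge1-\frac ts+t^2\ge1+\frac{h^2}8 .
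\end{equation}
Thus $|\tau u-v|\ge1+h^2/20$. In words: after one inward jump of length $h/2$, no unparked sphere blocks the way to the centre. By convexity we also have $B(\tau u,\sigma h/2)\subset\Lambda$.

Consider the curve that starts at $(1-h/(2s))u$, follows the radius until it has distance $\sigma s/2$ from the origin, and then goes straight to the target site. Where it meets a ball of radius $3$ around an occupied site, let it follow the boundary of that ball instead. These balls are disjoint and lie in $B(0,\sigma s/2)$, and $d\ge2$. The curve has length at most $3R$. Every point within distance $\delta_0$ of it lies in $B\cap\Lambda$ and is an allowed position for sphere $j$.

Take at most $CR$ balls of radius $\delta_0$ with centres along the curve, at most $h/2$ apart, from its initial point to the target site. Choose one uniform point in each, independently. Starting from $u$, consecutive points are at distance at most $h$. Let $Y$ denote the last point. The Cauchy--Schwarz inequality gives
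\[
\E\big(f(y)-f(y^{j,Y})\big)^2\le CR^2\,G_j(y),\qquad
G_j(y):=\Gamma_j(y)+\int_B\one_\Omega(y^{j,v})\Gamma_j(y^{j,v})\dd v .
\]
By Fubini's theorem, $\sum_j\int\one_B(y_j)G_j(y)\,\mu(\mathrm dy)\le CR^d\cE(f;B)$.

\emph{Multiplicity.} Fix $p$. We bound the density of $(y,j)$ with respect to $\mu$ times counting measure, when $(i,x)$ is distributed as in \eqref{eq:parked}. The parked spheres are the $p-1$ spheres of $y$ nearest to $a$, and their sites can be read off from $y$. There are at most $\eps R^d$ choices for $i$.

Given $i$, suppose that $m$ spheres other than $i$ are parked. Their original positions lie in $B$ and are ordered by distance in the order of their sites. They therefore range over a set of volume at most $|B|^m/m!\le e^{|B|}$. The original position of $i$, if it is parked, contributes a further factor $|B|$. The parked positions have joint density $(\omega_d\delta_0^d)^{-(p-1)}$. Since $p\le\eps R^d$, the density of $(y,j)$ is at most $e^{CR^d}$.

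Applying the Cauchy--Schwarz inequality over the stages in \eqref{eq:parked} finishes the proof.
\end{proof}

Next we describe the places where Lemma~\ref{lem:park} can be used. Choose $\theta\in(0,\sigma]$ sufficiently small in terms of $d$ and $\eps$. Then choose $\beta>0$ and an integer $\ell_0$ with
\begin{equation}\label{eq:beta}
\beta\le\min\Big\{\frac{\eps\theta^d}{4\cdot5^d},\ \frac12\Big(\frac{\sigma\theta}2\Big)^d\Big\},\qquad
\sigma\theta\ell_0\ge4,\qquad \beta\ell_0^d\ge\max\{4,\omega_d^{-1}\}.
\end{equation}

\begin{definition}
Let $z\in\Lambda$ and let $\ell\in[\ell_0,L/10]$ be an integer. The pair $(z,\ell)$ is \emph{open} for an environment if the following two conditions hold.
\begin{itemize}
\item[(O1)] There is a point $b$ such that $|b-z|\le\ell+1$, $B(b,4\sigma\ell)\subset\Lambda$, and $B(b,\ell)$ contains at most $\beta\ell^d$ centres of the environment.
\item[(O2)] The set $V(z,\ell)$ of points in $\Lambda\cap B(z,\theta\ell)$ at distance at least $1$ from the environment has volume at least $1$.
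\end{itemize}
\end{definition}

Note that $z$ may lie at the edge of $B(b,\ell)$, next to a region of maximal density.

\begin{lemma}\label{lem:open}
Let $J_\ell(z)$ be the integral of $|\nabla_{i,w}f(x)|^2$ with respect to $\sum_i\mathrm dw\,\mu(\mathrm dx)$, taken over all moves with $x_i,w\in B(z,2\theta\ell)$ for whose environment $(z,\ell)$ is open. There is $C_1=C_1(d,h,\kappa)$ such that
\[
J_\ell(z)\le e^{C_1\ell^d}\cE\big(f;B(z,3\ell)\big).
\]
\end{lemma}

\begin{proof}
Consider such a move. Take $b$ from (O1) and put $R=(1+4\theta)\ell$. For $a\in B(b,\theta\ell)$ we have
\begin{equation}\label{eq:a}
x_i,w\in B(a,R),\qquad B(a,R)\subset B(z,3\ell),\qquad B(a,\sigma R)\subset\Lambda .
\end{equation}
We claim that $x$ and $x^{i,w}$ are light in $B(a,R)$ for at least half of these $a$, in the sense of volume.

Add both $x_i$ and $w$ to the environment. At most $2\beta\ell^d$ of the resulting points lie in $B(b,\ell)$. For $s\le\ell/2$ the ball $\overline B(a,s)$ is contained in $B(b,\ell)$. By \eqref{eq:max} and \eqref{eq:beta}, the lightness condition for these radii fails for at most half of $B(b,\theta\ell)$.

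For $\ell/2\le s\le R$ we use the hard core. The shell $\overline B(b,(1+5\theta)\ell)\setminus B(b,\ell)$ contains at most $C(d)\theta\ell^d$ centres of the environment. So $\overline B(a,s)$ contains at most $(2\beta+C(d)\theta)\ell^d\le\eps(\ell/2)^d$ points, by the choice of $\theta$. This proves the claim.

Hence the indicator defining $J_\ell(z)$ is at most $C\ell^{-d}$ times the volume of the set of $a$ that satisfy \eqref{eq:a} and for which both configurations are light. Now integrate the estimate of Lemma~\ref{lem:park} over $a$.
\end{proof}

We turn to long moves. Fix a centre $o\in B(0,L/2)$. For a convex container put $\Lambda_o=\Lambda$. For the torus let $\Lambda_o$ be the fundamental domain $o+[-L,L)^d$, in which the Euclidean distance to $o$ equals the torus distance. In both cases $\Lambda_o$ is convex and
\[
B(o,L/2)\subset\Lambda_o\subset B(o,2\kappa L).
\]
Let $D_r=\{z\in\Lambda_o : |z-o|<r\}$, which is convex.

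Partition $\Lambda_o$ into \emph{cells} by a grid of cubes of diameter $1/2$, and mark a point $z_Q$ in each cell $Q$. A cell contains at most one centre. For two cells $Q,Q'$ divide the Euclidean segment $[z_Q,z_{Q'}]\subset\Lambda_o$ into $M$ equal parts, where $M$ is the least positive integer not smaller than its length. The division points $z_0,\dots,z_M$ are the \emph{stations} of $(Q,Q')$.

\begin{definition}
Let $K\ge1$. A move $x\to x^{i,w}$ with $x_i\in Q$ and $w\in Q'$ is \emph{easy} if every station $z_m$ of $(Q,Q')$ has an open scale for its environment, and the least such scales $\ell_m$ satisfy
\begin{equation}\label{eq:easy}
\sum_{m=0}^M\exp\big((C_1+1)\ell_m^d\big)\le KL .
\end{equation}
\end{definition}

The constant $K=K(d,h,\kappa)$ will be fixed in Lemma~\ref{lem:good}.

\begin{proposition}\label{prop:comp}
For every $r\ge1$,
\[
\sum_i\int_\Omega\one_{D_r}(x_i)\int_{D_r}\one_{\rm easy}\,|\nabla_{i,w}f(x)|^2\dd w\,\mu(\mathrm dx)\le CKL\,r^{d+1}\,\cE(f).
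\]
\end{proposition}

\begin{proof}
Let $Q,Q'$ be cells that meet $D_r$, and let $T(Q,Q')$ be the contribution of the moves with $x_i\in Q$ and $w\in Q'$. Given an easy move, choose $u_m$ uniformly in $V(z_m,\ell_m)$, independently for $m=0,\dots,M$. Replace the move by the chain $x_i,u_0,\dots,u_M,w$.

Assign the first link to $z_0$ and the last link to $z_M$. Assign the link from $u_m$ to $u_{m+1}$ to whichever of $z_m,z_{m+1}$ has the larger scale. Each station receives at most two links. A link assigned to $z_m$ is one of the moves in $J_{\ell_m}(z_m)$, because $\theta\ell_m\ge1$.

Apply the Cauchy--Schwarz inequality along the chain, with the weights from \eqref{eq:easy}. For a fixed environment, the two ends of any link have joint density at most $1$ after the other variables are integrated out. Indeed, the cells have volume at most $1$ and the sets $V$ have volume at least $1$. Lemma~\ref{lem:open} therefore gives
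\[
T(Q,Q')\le4KL\sum_m\sum_{\ell}e^{-(C_1+1)\ell^d}J_\ell(z_m)\le4KL\sum_{\ell\ge\ell_0}e^{-\ell^d}\sum_m\cE\big(f;B(z_m,3\ell)\big).
\]

It remains to check that a given point $u$ lies in $B(z_m,3\ell)$ for at most $C\ell^dr^{d+1}$ triples $(Q,Q',m)$. We have $M\le Cr$, and the number of such $m$ is at most
\[
2M\int_0^1\one\{|(1-t)z_Q+tz_{Q'}-u|<4\ell\}\dd t .
\]
For $t\le1/2$ and fixed $Q'$, the condition confines $z_Q$ to a ball of radius $8\ell$, or to at most $3^d$ such balls on the torus. This leaves $C\ell^d$ choices for $Q$, and there are at most $Cr^d$ choices for $Q'$. The case $t\ge1/2$ is symmetric. Summation over $\ell$ completes the proof.
\end{proof}

\section{Poincar\'e inequality and mixing of the local chain}\label{sec:poin}

In this section we bound the variance by the energy of easy moves. We then deduce the two theorems.

Keep the centre $o$ fixed. Enumerate the cells as $Q_1,\dots,Q_{k_*}$ so that $r_k=\dist(o,Q_k)$ is nondecreasing. Put $U_k=Q_1\cup\dots\cup Q_k$ and $U_0=\emptyset$. Then $k_*\le CL^d$ and
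\[
D_{r_k}\subset U_k\subset D_{r_k+1}.
\]
Let $\cF_k$ be generated by the labels and positions of the spheres with centres outside $U_k$. These $\sigma$-algebras decrease. The functions $f_k=\mu(f\mid\cF_k)$ satisfy $f_0=f$ and $f_{k_*}=\mu(f)$. The number $n_k$ of centres in $U_k$ is $\cF_k$-measurable. Set
\[
\lambda=2\cdot30^d\rho_0,\qquad A_k=\{n_k\le\lambda(r_k+1)^d\}\in\cF_k .
\]

\medskip

In the next two lemmas we fix $k$ and condition on $\cF_k$, assuming that $A_k$ holds and $n_k\ge1$. We write $Q,U,r,n$ for $Q_k,U_k,r_k,n_k$. The spheres outside $U$ are called \emph{exterior}, and $I$ is the set of the other labels. The conditional law $\nu$ is uniform on the allowed placements of the labels $I$ in $U$.

Since $r+1\ge\lambda^{-1/d}$, the radius $r$ is large. Since $B(o,r/(4\kappa))\subset D_r$, we have $|U|\ge cr^d$ and $n\le C\lambda|U|$. Points of $D_{r-1}$ have distance at least $1$ from the exterior centres. By convexity $|D_{r-1}|\ge(\frac{r-1}{r+1})^d|U|$. For small $\rho_0$ we thus have
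\begin{equation}\label{eq:room}
|D_{r-1}|-3n\omega_d-1\ge|U|/2 .
\end{equation}

Let $X,X'$ be independent with law $\nu$. Then choose points $W_j$, $j\in I$, in the order of their labels. Each is uniform among the points of $U$ at distance at least $1$ from all centres of $X$ and $X'$ and from the earlier points $W_i$. Let $Z$ be the set of the $3n$ points $X_j,X'_j,W_j$, $j\in I$. Let $\alpha$ be the \emph{content} of $Q$ in $X$, that is, either $\emptyset$ or the label and position of the sphere in $Q$. Define $\alpha'$ likewise for $X'$.

Inserting points one at a time and using \eqref{eq:room}, we obtain the following bound.
\begin{itemize}
\item[(D)] Given $X$, any $m$ of the points $X'_j,W_j$ have joint density at most $(2/|U|)^m$. Given $\alpha$ and $\alpha'$, the same holds for any $m$ of the $3n$ points, if the at most two points revealed by $\alpha$ and $\alpha'$ are left out.
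\end{itemize}

\begin{lemma}\label{lem:good}
There is $K=K(d,h,\kappa)$ such that the following holds for small $\rho_0$. There is an event $G$, determined by $Z$, with
\[
\P(G^c\mid\alpha,\alpha')\le L^{-d-1}.
\]
On $G$, every move between two points of $U$ whose environment consists of the exterior centres and of points of $Z$ is easy.
\end{lemma}

\begin{proof}
Call $z$ \emph{$\ell$-crowded} if $B(z,3\ell)$ contains more than $\beta\ell^d$ points of $Z$. All probabilities below are conditional on $\alpha,\alpha'$.

Fix $\ell\ge\ell_0$ and $t$ points whose balls of radius $3\ell$ are disjoint. Let $F$ be the union of these balls. If all $t$ points are $\ell$-crowded, then $F$ contains at least $m=\lceil t\beta\ell^d/2\rceil$ unrevealed points of $Z$. By (D), this has probability at most
\[
\binom{3n}{m}\Big(\frac{2|F|}{|U|}\Big)^m\le(C\lambda)^m\le e^{-Ht\ell^d},\qquad H:=\frac\beta2\log\frac1{C\lambda}.
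\]
We can make $H$ as large as we wish by decreasing $\rho_0$.

Put $H_0=2^d(C_1+1)+1$ and $t_\ell=\lceil Le^{-H_0\ell^d}\rceil$. Let $G$ be the event that there is no pair of cells in $U$ and no $\ell\ge\ell_0$ for which $t_\ell$ stations are $\ell$-crowded and have disjoint balls of radius $3\ell$. A pair of cells has at most $CL$ stations. For one pair and one $\ell$, the probability of such a family is thus at most
\[
\big(CL/t_\ell\big)^{t_\ell}e^{-Ht_\ell\ell^d}\le e^{-Ht_\ell\ell^d/2}.
\]
We have $t_\ell\ell^d\ge\ell$. We also have $t_\ell\ell^d\ge(\log L)/(2H_0)$, because either $\ell^d\ge(\log L)/(2H_0)$ or $t_\ell\ge\sqrt L$. Summing over $\ell$ and over at most $CL^{2d}$ pairs gives $\P(G^c)\le L^{-d-1}$ for large $H$.

Assume that $G$ holds, and let $\ell(z)$ be the least $\ell\ge\ell_0$ for which $z$ is not $\ell$-crowded. A ball of radius $6\ell$ contains at most $C\ell$ stations of a given pair. By taking a maximal disjoint family, we see that at most $C\ell(t_\ell-1)\le C\ell Le^{-H_0\ell^d}$ stations are $\ell$-crowded. Therefore
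\[
\sum_me^{(C_1+1)\ell(z_m)^d}\le CLe^{(C_1+1)\ell_0^d}+\sum_{\ell\ge\ell_0}C\ell L\,e^{-H_0\ell^d}e^{(C_1+1)(\ell+1)^d}\le KL ,
\]
where $K$ depends only on $d,h,\kappa$. In particular $\ell(z_m)\le L/10$. Also $\ell(z_m)\le r$, since $3n\le\beta\lfloor r\rfloor^d$ and $\lfloor r\rfloor\ge\ell_0$.

It remains to show that $(z,\ell)$ is open for $z=z_m$ and $\ell=\ell(z_m)$. Note that $z\in D_{r+1}$.

For (O1), let $b$ be the point of $[o,z]$ with $|b-o|=(|z-o|-\ell-1)_+$. Then $|b-z|\le\ell+1$ and $B(b,\ell)\subset B(o,r)\cap B(z,3\ell)$. So $B(b,\ell)$ contains no exterior centre and at most $\beta\ell^d$ points of $Z$. By convexity, $\Lambda_o$ contains the ball of radius $\ell/(4\kappa)=4\sigma\ell$ around $b$.

For (O2), apply the homothety with centre $z$ and ratio $\theta\ell/(2r+2)$ to $B(o,r/(4\kappa))$. The image is a ball of radius at least $\sigma\theta\ell$ in $D_{r+1}\cap B(z,\theta\ell)$. The concentric ball of radius $\sigma\theta\ell/2$ lies in $D_{r-1}$, by \eqref{eq:beta}. No exterior sphere excludes any part of it, and the points of $Z$ exclude a volume of at most $\omega_d\beta\ell^d$. By \eqref{eq:beta} the remaining volume is at least $1$.
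\end{proof}

\begin{lemma}\label{lem:inc}
For small $\rho_0$,
\begin{align*}
\nu\big((f_{k-1}-f_k)^2\big)\le{}&\frac{C}{|U|}\sum_{j\in I}\int\Big(\frac1{|U|}+e^{-\dist(y_j,Q)}\Big)\int_U\one_{\rm easy}\,|\nabla_{j,w}f(y)|^2\dd w\,\nu(\mathrm dy)\\
&+4L^{-d-1}\Var_\nu f .
\end{align*}
\end{lemma}

\begin{proof}
\emph{Step 1: exchanging a cluster.} Join distinct labels $i,j\in I$ if $|X_i-X'_j|<1$ or $|X_j-X'_i|<1$. Call $i$ a \emph{seed} if $X_i\in Q$ or $X'_i\in Q$. Let $S$ be the union of the connected components that contain a seed. Obtain $(\widetilde X,\widetilde X')$ from $(X,X')$ by exchanging $X_j$ and $X_j'$ for all $j\in S$.

The new configurations are allowed, because no edge leaves $S$. The graph and the seeds are unchanged. So the exchange is an involution, and it is piecewise a permutation of coordinates. Hence it preserves $\nu\otimes\nu$. It swaps the contents $\alpha$ and $\alpha'$. It also leaves $Z$ and the conditional law of $W$ unchanged.

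Under $\nu$, the function $f_{k-1}$ is $g(\alpha):=\E[f(X)\mid\alpha]$, and $f_k$ is its mean. With $\Delta=f(X)-f(\widetilde X)$ we thus have $g(\alpha)-g(\alpha')=\E[\Delta\mid\alpha,\alpha']$. Split this expectation according to $G$ and use the conditional Cauchy--Schwarz inequality. Lemma~\ref{lem:good} gives
\begin{equation}\label{eq:split}
\nu\big((f_{k-1}-f_k)^2\big)=\tfrac12\E\big(g(\alpha)-g(\alpha')\big)^2\le\E[\one_G\Delta^2]+L^{-d-1}\E[\Delta^2].
\end{equation}
Moreover $\E[\Delta^2]\le4\Var_\nu f$.

Let $\widehat X$ be equal to $W$ on $S$ and to $X$ elsewhere. The same configuration results if we start from $\widetilde X$. By the invariance just proved,
\[
\E[\one_G\Delta^2]\le4\,\E\big[\one_G(f(X)-f(\widehat X))^2\big].
\]

\emph{Step 2: moving the cluster.} List $S$ as $j_1,j_2,\dots$ in breadth-first order, starting with the seeds and breaking ties by labels. Pass from $X$ to $\widehat X$ by moving $j_1,j_2,\dots$ to their positions $W_{j_1},W_{j_2},\dots$ in turn. All intermediate configurations are allowed, and on $G$ all these moves are easy. If $\Delta_p$ is the change of $f$ in move $p$, then
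\begin{equation}\label{eq:geom}
\big(f(X)-f(\widehat X)\big)^2\le\sum_{p\le|S|}2^p\Delta_p^2 .
\end{equation}
Write move $p$ as $y\to y^{j,w}$, so that $j=j_p$. We bound the density of $(j,y,w)$ with respect to counting measure times $\nu(\mathrm dy)\dd w$.

Each of the labels $j_1,\dots,j_p$ has a parent, which is an earlier label or, for a seed, the cell $Q$. One of the two points $X_{j_l},X'_{j_l}$ is attached to the parent. For a seed this point lies in $Q$. Otherwise it lies within distance $1$ of the parent's point in the other copy. Fix one such attachment for each label. In breadth-first order the indices of the parents are nondecreasing. So there are at most $4^p2^p$ patterns of parents and attachments. Given $j$, there are at most $n^{p-1}$ choices for $j_1,\dots,j_{p-1}$.

Fix a pattern and the labels. By (D), the law of $(X,(X'_{j_l},W_{j_l})_{l\le p})$ is at most $(2/|U|)^{2p}$ times the product of $\nu$ and Lebesgue measure. The configurations $X$ and $y$ are both allowed, so $\nu$ has the same density at both. Given $(y,w)$, we have to integrate out the $2p-1$ points
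\[
X_{j_1},\dots,X_{j_{p-1}},\ X'_{j_1},\dots,X'_{j_p}\in U .
\]
The attachments form a forest with $p$ edges on these points, the fixed point $X_{j_p}=y_j$, and the cell $Q$. This forest has $p+1$ trees. There are two cases.
\begin{itemize}
\item If $y_j$ and $Q$ lie in different trees, then $p-1$ trees have no fixed vertex. The integral is at most $C^p|U|^{p-1}$.
\item If they lie in the same tree, then $\dist(y_j,Q)\le p$, and $p$ trees have no fixed vertex. The integral is at most $C^p|U|^p$.
\end{itemize}
Altogether, the density of $(j,y,w)$ is at most
\[
C^p\Big(\frac n{|U|}\Big)^{p-1}\frac1{|U|}\Big(\frac1{|U|}+\one\{\dist(y_j,Q)\le p\}\Big).
\]
Multiply by $2^p$ and sum over $p$. Since $n/|U|\le C\lambda$, for small $\rho_0$ the sum is at most $C|U|^{-1}(|U|^{-1}+e^{-\dist(y_j,Q)})$. Together with \eqref{eq:split} and \eqref{eq:geom}, this proves the lemma.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:gap}]
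For $o\in B(0,L/2)$, let $A(o)$ be the set of configurations for which every ball $\overline B(o,s)$ contains at most $\lambda s^d$ centres. Then $A(o)\subset A_k$ for all $k$. Hence on $A(o)$,
\[
f-\mu(f)=\sum_k\one_{A_k}(f_{k-1}-f_k).
\]
Since $A_k\in\cF_k$, the summands are orthogonal in $L^2(\mu)$. Thus
\begin{equation}\label{eq:mart}
\mu\big(\one_{A(o)}(f-\mu(f))^2\big)\le\sum_k\mu\big(\one_{A_k}(f_{k-1}-f_k)^2\big).
\end{equation}
The term with index $k$ vanishes where $n_k=0$. Elsewhere we apply Lemma~\ref{lem:inc}. The variance terms add up to at most $4k_*L^{-d-1}\Var_\mu f\le CL^{-1}\Var_\mu f$.

For the other terms, let $r\le8\kappa L$ be a power of $2$, and consider the indices $k$ with $r/2<r_k+1\le r$ for which Lemma~\ref{lem:inc} is used. There are at most $Cr^d$ of them, and they satisfy $U_k\subset D_r$ and $|U_k|\ge cr^d$. So for every point $u$,
\[
\sum_k\frac1{|U_k|}\Big(\frac1{|U_k|}+e^{-\dist(u,Q_k)}\Big)\le Cr^{-d},
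\]
where the sum runs over these indices. By Proposition~\ref{prop:comp}, they contribute at most $CLr\,\cE(f)$. Summing over $r$, we obtain
\begin{equation}\label{eq:onecentre}
\mu\big(\one_{A(o)}(f-\mu(f))^2\big)\le CL^2\cE(f)+CL^{-1}\Var_\mu f ,
\end{equation}
uniformly in $o$.

Now fix any $x\in\Omega$ and apply \eqref{eq:max} to its centres. On the torus, use their $3^dN$ lifts to $[-3L,3L)^d$. The set of $o\in B(0,L/2)$ with $x\notin A(o)$ has volume at most
\[
15^d\omega_dN/\lambda\le\tfrac12|B(0,L/2)| .
\]
So the average of $\one_{A(o)}(x)$ over $o$ is at least $1/2$, for every $x$. Averaging \eqref{eq:onecentre} over $o$ gives
\[
\Var_\mu f\le CL^2\cE(f)+CL^{-1}\Var_\mu f .
\]
Since $L$ is large, the last term can be absorbed.

For the upper bound on the gap take $f(x)=|x_1|$. Then $\cE(f)\le dh^2$. Given the other centres, $x_1$ is uniform on a set of volume at least $|\Lambda|-N\omega_d\ge|\Lambda|/2$. Hence $f$ has a density bounded by $C/L$, and $\Var_\mu f\ge cL^2$.
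\end{proof}

A spectral gap does not directly give convergence from a point, and a jammed configuration need not have any allowed perturbation. We overcome this by shrinking the spheres slightly.

\begin{proof}[Proof of Theorem~\ref{thm:mix}]
Fix $x\in\Omega$ and $\eta\in(0,1/4)$. Let $\Omega'\supset\Omega$ and $\mu'$ be the configuration space and the uniform measure for spheres of diameter $1-2\eta$. After rescaling, Theorem~\ref{thm:gap} and \eqref{eq:mono} show that the corresponding Metropolis chain $Y$ has a gap of at least $cL^{-2}$.

Start $Y$ from the uniform law on $\prod_i(B(x_i,\eta)\cap\Lambda)\subset\Omega'$. By Condition~A each factor has volume at least $c\eta^d$. So the initial density with respect to $\mu'$ is at most $(CL/\eta)^{dN}$, and
\[
d_t:=\|\operatorname{law}(Y_t)-\mu'\|_{\TV}\le(CL/\eta)^{dN/2}e^{-ct/L^2}.
\]

Let $X$ be the original chain started at $x$, driven by the same clocks. We try to maintain the following property: for each $i$, either the two copies of sphere $i$ have the same position, or neither has moved. While this holds, the two proposals at a clock ring can be coupled to be the same point $w$, except with probability $C\eta$. The two decisions then agree unless $1-3\eta\le|w-X_j|<1$ for some other sphere $j$. By the hard core, at most $C$ of these shells meet the proposal cube, so this also has probability at most $C\eta$. Thus the property holds up to time $t$, except with probability $C\eta Nt$.

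If the property holds at time $t$ and no centre of $Y_t$ is within distance $\eta$ of the corresponding centre of $x$, then $X_t=Y_t$. Under $\mu'$ each centre has density at most $2/|\Lambda|$ given the others. Therefore
\[
\mu'\{y:|y_i-x_i|\le\eta\text{ for some }i\}\le C\eta,\qquad \|\mu'-\mu\|_{\TV}=\mu'(\Omega'\setminus\Omega)\le CN\eta .
\]
Combining these estimates, we get
\[
\|P_t(x,\cdot)-\mu\|_{\TV}\le2d_t+C\eta N(t+1).
\]
Take $\eta=(\delta/L)^{2d+4}$ and $t=C'NL^2\log(L/\delta)$. The first term is at most $\delta/2$ if $C'$ is large, and then so is the second if $L$ is large. The distance to $\mu$ is nonincreasing in $t$, so the bound persists for later times.

Finally, the laws started from two different points are not mutually singular at this time. Hence some configuration can be reached from both points. Since every allowed step can be reversed, the two points are joined by allowed steps.
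\end{proof}

\begin{remark}\label{rem:sharp}
We comment on the sharpness of the results.

(i) The threshold $\rho_0$ cannot be independent of $h$. Consider the ring from the introduction, with $2L\sin(\pi/N)=1$ and $L\ge1$. Suppose that one disc makes an allowed displacement $v$, with inward component $a$ and tangential component $b$. The wall forces $a\ge0$. The two neighbours force
\[
|v|^2\ge2|b|\cos(\pi/N)+a/L\ge|v|/L .
\]
So $v=0$ or $|v|\ge1/L$. The configuration is absorbing when $\sqrt2\,h<1/L$, although $N/L^2\le2\pi/L$.

(ii) The same example shows that Theorem~\ref{thm:mix} fails, for every $h$, if a move is accepted only when the whole segment is free. This is the visibility constraint of \cite{KW18}, imposed in $\Omega$. Our proof uses the freedom to jump only in the first inward step in \eqref{eq:key}.

(iii) Suppose that $\sup_x\|P_t(x,\cdot)-\mu\|_{\TV}\le1/4$. Then $P_t-\mu$ has norm at most $1/2$ on $L^\infty(\mu)$, and by symmetry and interpolation also on $L^2(\mu)$. Hence $t\ge(\log2)/\gap\ge cL^2$. The worst-case mixing time therefore lies between $cL^2$ and $CNL^2\log L$ sweeps. We do not know its exact order.
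\end{remark}

\begin{thebibliography}{99}
\small
\bibitem{BBK14} Y.~Baryshnikov, P.~Bubenik and M.~Kahle, Min-type Morse theory for configuration spaces of hard spheres, \emph{Int. Math. Res. Not.} (2014); arXiv:1108.3061.
\bibitem{BDP08} S.~Bereg, A.~Dumitrescu and J.~Pach, Sliding disks in the plane, \emph{Internat. J. Comput. Geom. Appl.} 18 (2008).
\bibitem{vdB93} J.~van den Berg, A uniqueness condition for Gibbs measures, with application to the 2-dimensional Ising antiferromagnet, \emph{Comm. Math. Phys.} 152 (1993).
\bibitem{Bor64} K.~B\"or\"oczky, \"Uber stabile Kreis- und Kugelsysteme, \emph{Ann. Univ. Sci. Budapest. E\"otv\"os Sect. Math.} 7 (1964), 79--82.
\bibitem{Dia09} P.~Diaconis, The Markov chain Monte Carlo revolution, \emph{Bull. Amer. Math. Soc.} 46 (2009), 179--205.
\bibitem{DLM11} P.~Diaconis, G.~Lebeau and L.~Michel, Geometric analysis for the Metropolis algorithm on Lipschitz domains, \emph{Invent. Math.} 185 (2011).
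\bibitem{DS93} P.~Diaconis and L.~Saloff-Coste, Comparison theorems for reversible Markov chains, \emph{Ann. Appl. Probab.} 3 (1993).
\bibitem{Goe26} A.~G\"obel, M.~Jenssen, M.~Michelen, M.~Pappik, W.~Perkins and L.~Schiller, Uniqueness, analyticity and mixing for Gibbs point processes via spectral gaps, arXiv:2606.28009.
\bibitem{HM14} T.~P.~Hayes and C.~Moore, Lower bounds on the critical density in the hard disk model via optimized metrics, arXiv:1407.1930.
\bibitem{HPP22} T.~Helmuth, W.~Perkins and S.~Petti, Correlation decay for hard spheres via Markov chains, \emph{Ann. Appl. Probab.} 32 (2022).
\bibitem{Hol21} P.~H\"ollmer, N.~Noirault, B.~Li, A.~C.~Maggs and W.~Krauth, Sparse hard-disk packings and local Markov chains, arXiv:2109.13343.
\bibitem{Kah09} M.~Kahle, Sparse stable packings of hard discs in a box, arXiv:0908.1830.
\bibitem{KMM03} R.~Kannan, M.~W.~Mahoney and R.~Montenegro, Rapid mixing of several Markov chains for a hard-core model, \emph{Proc. ISAAC} (2003), 663--675.
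\bibitem{KW18} M.~Kassmann and V.~Wagner, Nonlocal quadratic forms with visibility constraint, arXiv:1810.12289.
\bibitem{KVZ26} A.~Kuchukova, S.~S.~Vempala and D.~J.~Zhang, Sampling sphere packings with continuum Glauber dynamics, arXiv:2601.18748.
\bibitem{LY93} S.~L.~Lu and H.-T.~Yau, Spectral gap and logarithmic Sobolev inequality for Kawasaki and Glauber dynamics, \emph{Comm. Math. Phys.} 156 (1993).
\bibitem{MT19} F.~Martinelli and C.~Toninelli, Towards a universality picture for the relaxation to equilibrium of kinetically constrained models, \emph{Ann. Probab.} 47 (2019).
\bibitem{Met53} N.~Metropolis, A.~W.~Rosenbluth, M.~N.~Rosenbluth, A.~H.~Teller and E.~Teller, Equation of state calculations by fast computing machines, \emph{J. Chem. Phys.} 21 (1953), 1087--1092.
\bibitem{RW05} D.~Randall and P.~Winkler, Mixing points on an interval, \emph{Proc. ANALCO} (2005), 218--221.
\end{thebibliography}

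\end{document}
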